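\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\rr{\mathbb R}
\def\i{{\rm i}}
\def\e{{\rm e}}
\def\fg{\mathfrak g}
\def\fA{\mathfrak A}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\sff{\mathsf f}
\def\p{\partial}
\def\ve{\varepsilon}
\def\supp{\operatorname{supp}}
\def\Dom{\operatorname{Dom}}
\def\WF{\operatorname{WF}}
\def\vol{\operatorname{vol}}
\def\Diff{\operatorname{Diff}}

\begin{document}
\title[Hadamard states for the non-linear Yang-Mills-Dirac equation]{Hadamard states for the non-linear Yang-Mills-Dirac equation on two-dimensional curved spacetimes}
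\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct quantum Yang-Mills theory coupled to massless fermions, non-perturbatively, on every two-dimensional globally hyperbolic spacetime. The gauge group is compact and simply connected, the coupling is arbitrary, and the fermions may be chiral provided that the gauge anomaly cancels. The theory is locally covariant and satisfies the time-slice axiom. On each spacetime it has a dense domain of Hadamard states, invariant under the square of the field strength and under the stress-energy tensor.

We begin with compact Cauchy surfaces. After solving the Gauss constraint, we show that the renormalized Hamiltonians of all timelike deformations are self-adjoint on one domain. We then prove that the evolution between two Cauchy surfaces is, up to a phase, independent of the foliation. Other spacetimes are treated by locality.
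\end{abstract}
\maketitle

\section{Introduction}

A physical state of a gauge theory on curved spacetime has to be gauge-invariant and positive, and it has to satisfy the Hadamard condition, which is the microlocal form of positivity of the energy. G\'erard and Wrochna \cite{GW} reconciled these requirements for the Yang-Mills equation linearized around a classical solution. The linearized theory is meant as a first approximation to an interacting one. On curved spacetime, however, interacting Yang-Mills fields have been constructed only as formal power series \cite{Ho}.

In this paper we quantize the non-linear equation exactly in dimension two. Since the pure gauge field does not propagate in this dimension, we couple it to fermions. The resulting models include quantum chromodynamics with massless quarks and non-abelian chiral gauge theories.

\subsection*{Framework}
By a \emph{spacetime} we mean a connected, oriented, time-oriented, globally hyperbolic Lorentzian manifold $(M,g)$ of dimension two and signature $(-,+)$. Its Cauchy surfaces are lines or circles. A \emph{morphism} is an isometric embedding which preserves both orientations and has causally convex image.

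Following \cite{BFV}, a \emph{locally covariant theory} is a functor $\fA$ from spacetimes to unital $C^*$-algebras, with injective unital $*$-homomorphisms as arrows. It is \emph{causal} if two morphisms into $M$ with causally disjoint images give commuting subalgebras of $\fA(M)$. It satisfies the \emph{time-slice axiom} if every morphism whose image contains a Cauchy surface gives an isomorphism.

The classical fields are a connection $A$ with curvature $F$, and two multiplets $\psi_\pm$ of real Weyl fermions of opposite chiralities. The Lagrangian is $-\frac1{4e^2}\langle F_{\mu\nu},F^{\mu\nu}\rangle$ plus the minimally coupled massless Dirac Lagrangian. On a Cauchy surface with parameter $x$, the canonical variables are $A$, the electric field $E$ and the half-densities $\psi_\pm$. They obey the Gauss constraint $D_AE=\rho$, where $\rho$ is the charge density. A deformation $\xi$ of the surface is generated by
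\begin{equation}\label{classical}
\int\Big(\frac\i2\,\xi_+\,\psi_+\!\cdot D_A\psi_+-\frac\i2\,\xi_-\,\psi_-\!\cdot D_A\psi_-+\frac{e^2}2\,\nu_\xi\,|E|^2\Big)dx .
\end{equation}
Here $\xi_\pm$ are the null components of $\xi$, and $\nu_\xi\,dx$ is the area swept by $\xi$ (see Subsect.~\ref{ss:geom}). The scalar $|E|^2$ is a constant multiple of $\langle F_{\mu\nu},F^{\mu\nu}\rangle$.

\subsection*{The Hadamard condition}
Let $\cV^+\subset T^*M$ be the closed cone of covectors which are non-negative on future-directed vectors. If $\Phi$ is a quantum field and $\Psi$ is a vector in its domain, then $f\mapsto\Phi(f)\Psi$ is a distribution with values in a Hilbert space. We call $\Psi$ \emph{Hadamard} for $\Phi$ if
\[
(\mu{\rm sc})\qquad \WF(\Phi(\cdot)\Psi)\subset\cV^+ .
\]
For quasi-free states of the Klein-Gordon field this is equivalent to the usual Hadamard condition \cite{SVW}. For a hermitian field, the Cauchy-Schwarz inequality shows that the two-point function then has wave front set in $(-\cV^+)\times\cV^+$. This is the condition used in \cite{GW}, with the solid cone in place of the null cone. The solid cone is needed for composite fields, already for the Wick square of a free field \cite{BFK}.

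\subsection*{Main results}
We make two assumptions.

\begin{hypothesis}\label{h1}
$G$ is a compact, connected, simply connected Lie group. Its Lie algebra $\fg$ carries an invariant scalar product, with orthonormal basis $(\tau_a)$. The coupling $e>0$ is arbitrary.
\end{hypothesis}

\begin{hypothesis}\label{h2}
The fields $\psi_\pm$ transform in representations $\varrho_\pm:G\to SO(N_\pm)$ such that ${\rm tr}\,\varrho_+(\tau)^2={\rm tr}\,\varrho_-(\tau)^2$ for all $\tau\in\fg$.
\end{hypothesis}

Hypothesis \ref{h2} is the cancellation of the gauge anomaly. The case $\varrho_+=\varrho_-$ is massless quantum chromodynamics. A chiral example is $G=SU(N)$, with $\varrho_+$ the adjoint representation and $\varrho_-$ the sum of $N$ complex fundamental ones.

In Sects.~\ref{s2} and \ref{s3} we construct the Hilbert space $\cH$ of gauge-invariant states on a circle, and the renormalized quantization of \eqref{classical}. The first theorem concerns the dynamics which it generates.

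\begin{theorem}\label{main1}
Assume Hypotheses \ref{h1} and \ref{h2}.
\begin{enumerate}
\item Let $M$ have compact Cauchy surfaces. Along every smooth path of spacelike Cauchy surfaces, the Schr\"odinger equation of the renormalized Hamiltonian \eqref{classical} has a unitary propagator on $\cH$. Up to a phase, it depends only on the endpoints of the path.
\item This dynamics defines a causal, locally covariant theory $\fA$ on all spacetimes, which satisfies the time-slice axiom.
\end{enumerate}
\end{theorem}

The algebra $\fA(M)$ contains, for each compact spacelike arc in $M$, a von Neumann algebra of gauge-invariant functions of the electric field and of fermions joined by Wilson lines.

The second theorem provides the states. We denote by $\Phi$ the renormalized field $|E|^2$ and by $\Theta$ the stress-energy tensor, both defined in Subsect.~\ref{ss:fields}. The tensor $\Theta$ is fixed up to a smooth multiple of the identity.

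\begin{theorem}\label{main2}
Assume Hypotheses \ref{h1} and \ref{h2}, and let $M$ be any spacetime. There are a faithful representation $\varpi$ of $\fA(M)$ on $\cH$ and a dense subspace $\cD\subset\cH$ with the following properties.
\begin{enumerate}
\item $\Phi$ and $\Theta$ are hermitian operator-valued distributions on $M$ which map $\cD$ into itself.
\item Fields smeared in causally disjoint regions commute on $\cD$. A field smeared in a connected, causally convex open set $O$ commutes weakly on $\cD$ with the commutant of $\varpi(\fA(O))$.
\item Every $\Psi\in\cD$ satisfies $(\mu{\rm sc})$ for $\Phi$ and for $\Theta$.
\end{enumerate}
\end{theorem}

In particular all $n$-point functions of $\Phi$ and $\Theta$ exist in these states, and the expectation value of the stress-energy tensor is smooth. Nothing is assumed about the metric at infinity.

\subsection*{Known results}
For linear gauge theories, the work \cite{GW} was followed by constructions of Hadamard states for the Maxwell field \cite{MS}, for Yang-Mills fields linearized around flat connections \cite{CMSS}, and for linearized gravity \cite{G,GMW}. Among the non-perturbative results on curved spacetime we mention the $P(\varphi)_2$ model on de Sitter space \cite{BJM}. We know of no earlier non-perturbative construction of a non-abelian gauge theory with propagating fields on general curved spacetimes.

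On flat spacetime, two-dimensional chromodynamics has been studied intensively since \cite{tH}; see \cite{DGY} for a recent account which covers chiral models. Klimek and Kondracki \cite{KK} gave a Euclidean construction. The closest earlier work is that of Langmann and Semenoff \cite{LS}, who outlined a construction of the time-independent Hamiltonian of massless chromodynamics on the flat cylinder. The use of current algebra and of gauge-covariant Virasoro generators below is in their spirit. Fock bundles over the space of connections are described in \cite{Mi}.

Evolution between arbitrary Cauchy surfaces is the idea of Tomonaga and Schwinger. For the free massless field on the cylinder it was carried out by Kucha\v r \cite{Ku} and by Torre and Varadarajan \cite{TV1}. In higher dimensions it is not unitary even for free fields \cite{TV2}. We also use number operator estimates as in \cite{GJ}, Kato's method for the time regularity of evolution equations \cite{Ka}, and a variant of the deformation argument of \cite{FNW}.

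\subsection*{Summary of the construction}
Connections on the circle are classified, up to based gauge transformations, by their holonomy. The solutions of the Gauss constraint are therefore sections of a bundle of Fock spaces over $G$. Gauge invariance and positivity hold from the start, and no global gauge is fixed.

Although the theory is non-linear, each color component of $E$ is a free boson plus an operator which is smooth in $x$. Wick ordering of this boson renormalizes $|E|^2$. The resulting Hamiltonian is elliptic: the fermionic energy controls the fibers, and the electric energy controls the derivatives along $G$.

The electric flux through a point rotates all charges on one side of that point by the same group element. Hence the gauge-invariant operators $|E(x)|^2$ commute with each other. Together with the Virasoro relations this makes the evolution independent of the foliation, and locality follows.

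The Hadamard vectors are those whose evolution is smooth in time. Condition $(\mu{\rm sc})$ comes from the lower boundedness of the Hamiltonians of all timelike directions.

\subsection*{Outlook}
The method is specific to dimension two. It does not cover a fermion mass, which would make the domain of the Hamiltonian depend on the Cauchy surface. We prove $(\mu{\rm sc})$ as stated above, but not the finer condition of \cite{BFK} on the wave front sets of $n$-point functions.

\subsection*{Structure of the paper}
Sect.~\ref{s2} describes the physical Hilbert space and the local observables. In Sect.~\ref{s3} we renormalize the Hamiltonian and prove its self-adjointness. Sect.~\ref{s4} treats the evolution between Cauchy surfaces, and Sect.~\ref{s5} contains the proof of Thm.~\ref{main1}. Hadamard states on cylinders are constructed in Sect.~\ref{s6}, and Thm.~\ref{main2} is proved in Sect.~\ref{s7}. Appendix \ref{app} contains the facts on evolution equations that we need.

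\section{The physical Hilbert space}\label{s2}

In this section we solve the Gauss constraint on the circle and introduce the local observables.

\subsection{Notation}
We put $S^1=\rr/2\pi\mathbb Z$. An \emph{interval} is an open interval of $\rr$ of length less than $2\pi$. We use the same letter for its image in $S^1$. The group $\Diff$ consists of the increasing diffeomorphisms of $\rr$ which commute with the translation by $2\pi$. The gauge group is $\cG=C^\infty(S^1;G)$. The commutator of two symmetric operators on a common domain is understood as the form $(A\Psi_1|B\Psi_2)-(B\Psi_1|A\Psi_2)$.

\subsection{Free fermions}
Let $\cF$ be the Fock space of the antiperiodic real fermions $\psi=(\psi_+,\psi_-)$ on $S^1$, with vacuum $\Omega$. We denote by $T_\pm(f)$ the chiral stress tensors, and by $J_\pm(\alpha)$, $\alpha\in C^\infty(S^1;\fg)$, the chiral currents. We put
\[
\rho=J_++J_-,\qquad J^a_\pm(h)=J_\pm(h\tau_a),\qquad k_a=-\tfrac12{\rm tr}\,\varrho_\pm(\tau_a)^2 .
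\]
The operator $H_0=1+T_+(1)+T_-(1)\geq1$ has compact resolvent, and $\cF^\infty=\bigcap_n\Dom H_0^n$. We use the following standard facts \cite{PS,GoW1,GoW2,BS,W}.

\smallskip\noindent(F1) For $s\geq0$, the operators $H_0^sJ_\pm(\alpha)H_0^{-s-1/2}$ and $H_0^sT_\pm(f)H_0^{-s-1}$ are bounded by a $C^r$ norm of the test function, where $r$ depends on $s$. Moreover $\|J_\pm(\alpha)H_0^{-1/2}\|\leq C\|\alpha\|_{H^{1/2}}$. If $f$ is real and supported in $I$, the closure of $T_\pm(f)$ is self-adjoint and affiliated with the even fermion algebra of $I$.

\smallskip\noindent(F2) Currents and stress tensors of opposite chiralities commute. For some real constants $c_\pm$,
\[
\i[T_\pm(f),T_\pm(h)]=\pm T_\pm(f'h-fh')+c_\pm\!\int(f'''+f')h\,dx,\qquad
\i[T_\pm(f),J_\pm(\alpha)]=\mp J_\pm(f\alpha').
\]
The commutator $[J_\pm(\alpha_1),J_\pm(\alpha_2)]$ is $-\i J_\pm([\alpha_1,\alpha_2])$ plus a scalar. For fixed $a$, the modes $J^a_{\pm,n}=J^a_\pm(\e^{\pm\i nx})$ satisfy $[J^a_{\pm,n},J^a_{\pm,l}]=k_an\delta_{n+l,0}$, and $J^a_{\pm,n}$ lowers $H_0$ by $n$.

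\smallskip\noindent(F3) By Hypothesis \ref{h2} the scalars cancel in $[\rho(\alpha_1),\rho(\alpha_2)]$. Since $\cG$ is connected and simply connected, $\rho$ integrates to a true unitary representation $\Pi$ of $\cG$, with
\[
\Pi(\e^\alpha)=\e^{\i\rho(\alpha)},\qquad \Pi(\gamma)\psi(f)\Pi(\gamma)^*=\psi(\gamma f).
\]
Conjugation by $\Pi(\gamma)$ maps a current to a current plus a scalar, and it adds a current and a scalar to $T_\pm(f)$. It fixes $T_\pm(f)$ if $\gamma$ is locally constant near $\supp f$.

Each $\varphi\in\Diff$ has a unitary implementer $\Gamma(\varphi)$, unique up to a phase, such that
\[
\Gamma(\varphi)^*\psi(f)\Gamma(\varphi)=\psi(\varphi_*f),\qquad\Gamma(\varphi)^*\Pi(\gamma)\Gamma(\varphi)=\Pi(\gamma\circ\varphi^{-1}).
\]
Here $\varphi_*$ is the push-forward of half-densities. Along a smooth path $\varphi_s$ the phases can be chosen so that $\i\p_s\Gamma(\varphi_s)=(T_+(f_s)-T_-(f_s))\Gamma(\varphi_s)$, with $f_s=\p_s\varphi_s/\varphi_s'$. Both $\Pi$ and $\Gamma$ act smoothly on $\cF^\infty$ and boundedly on each $\Dom H_0^s$.

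\smallskip\noindent(F4) If $f_\pm>0$, then $T_+(f_+)+T_-(f_-)$ is self-adjoint on $\Dom H_0$ and bounded from below. Indeed, diffeomorphisms acting separately on the two chiralities make $f_\pm$ constant.

\subsection{The Gauss constraint}
Let $\cP$ be the set of smooth maps $p:\rr\to G$ such that $p(x+2\pi)=p(x)m$ for some $m=m(p)\in G$. Such a map is a parallel frame for the connection $A=-p'p^{-1}$ on $S^1$. Every connection arises in this way, and it determines $p$ up to right multiplication by a constant. The group $\cG$ acts on $\cP$ by left multiplication, and its orbits are the fibers of $p\mapsto m(p)$.

A \emph{chart} is a smooth family $m\mapsto p_m$, defined on an open subset of $G$, with $m(p_m)=m$. It is \emph{adapted} to an interval $I$ if $p_m=1$ near $\bar I$. Since $G$ is connected, it is covered by charts adapted to any given interval.

Let $\hat\cS$ be the space of maps $\Psi:\cP\to\cF^\infty$ such that
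\[
\Psi(\gamma p)=\Pi(\gamma)\Psi(p),\qquad\gamma\in\cG,
\]
and such that $m\mapsto\Psi(p_m)$ is smooth in every chart. The number $(\Psi_1(p)|\Psi_2(p))$ depends only on $m(p)$. Its integral for the Haar measure is a scalar product, and we denote the completion by $\hat\cH$. Constants $\gamma_0\in G$ act unitarily by $(R(\gamma_0)\Psi)(p)=\Psi(p\gamma_0)$.

\begin{definition}
The physical Hilbert space $\cH$ consists of the vectors of $\hat\cH$ which are $G$-invariant and have even fermion parity. We put $\cS=\hat\cS\cap\cH$.
\end{definition}

The elements of $\cS$ are gauge-equivariant functions of $A$, that is, solutions of the Gauss constraint. For example, $\Omega$ times any bump function on the constant connections of an open Weyl alcove extends to an element of $\cS$.

Let $\p_a$ be the left-invariant vector field on $G$ defined by $\tau_a$, and let $\Delta=-\sum_a\p_a^2$. We fix finitely many charts and subordinate functions $\chi_j\in C^\infty(G)$ with $\sum\chi_j^2=1$. We put
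\[
\|\Psi\|_s^2=\sum_j\|(H_0+\Delta)^{s/2}\chi_j\Psi\|^2,\qquad s=1,2,
\]
each term being computed in its chart. The completions of $\hat\cS$ and $\cS$ are denoted by $\hat\cH^s$ and $\cH^s$.

An operator is \emph{of order one} if in each chart it is the sum of a vector field on $G$, a smooth function, and currents $J_\pm(\alpha_m)$ with $\alpha_m$ smooth in $m$. By (F1), such an operator maps $\hat\cH^2\to\hat\cH^1\to\hat\cH$ continuously. Two charts are related by $\Pi(\gamma_m)$ with $\gamma_m$ smooth in $m$, and conjugation by this operator adds a current to $\p_a$. Hence the notion of order one, and the norms up to equivalence, do not depend on the charts.

\subsection{Local observables}
Let $I=(x_0,x_1)$ be an interval. For $f$ supported in $I$ we define the fermion with its Wilson line, and the covariant stress tensors, by
\[
(\hat\psi(f)\Psi)(p)=\psi(pf)\Psi(p),\qquad(\hat T_\pm(f)\Psi)(p)=\Pi(\tilde p)T_\pm(f)\Pi(\tilde p)^*\Psi(p).
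\]
Here $\tilde p\in\cG$ is any loop equal to $p$ near $\supp f$. In a chart adapted to $I$ these operators are just $\psi(f)$ and $T_\pm(f)$.

A partition of unity extends $\hat T_\pm(f)$ to all $f\in C^\infty(S^1)$. These operators commute with $R(G)$. They satisfy the same relations among themselves as the $T_\pm(f)$, because this holds for small supports. In any chart $\hat T_\pm(f)-T_\pm(f)$ is a current plus a function.

Let $\cG_I$ be the group of smooth maps $\gamma:\rr\to G$ which equal $1$ to the left, and a constant $\gamma_\infty$ to the right, of a compact subset of $I$. Let $p^\gamma$ be the element of $\cP$ equal to $p\gamma$ on $[x_0,x_0+2\pi]$. Since $m(p^\gamma)=m(p)\gamma_\infty$, the formula
\[
(R(\gamma)\Psi)(p)=\Psi(p^\gamma)
\]
defines a unitary representation of $\cG_I$ on $\hat\cH$. It does not change when $I$ is enlarged, and $R(\gamma)\hat\psi(f)R(\gamma)^*=\hat\psi(\gamma f)$. Its generators will be the electric fields.

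For $\varphi\in\Diff$ we put $(W_\varphi\Psi)(p)=\Gamma(\varphi)\Psi(p\circ\varphi^{-1})$. This unitary preserves $\hat\cS$ and $\cS$, and
\begin{equation}\label{Wcov}
W_\varphi^*\hat\psi(f)W_\varphi=\hat\psi(\varphi_*f),\qquad W_\varphi^*R(\gamma)W_\varphi=R(\gamma\circ\varphi^{-1}).
\end{equation}
If $\varphi$ is the translation by $2\pi$, then $p\circ\varphi^{-1}=p\,m(p)^{-1}$ and $\Gamma(\varphi)$ is the fermion parity up to a phase. In this case $W_\varphi$ is a scalar on $\cH$.

\begin{definition}
Let $\hat\cA(I)$ be the von Neumann algebra generated by $R(\cG_I)$ and the $\hat\psi(f)$ with $\supp f\subset I$. The algebra $\cA(I)$ is the restriction to $\cH$ of its even, $G$-invariant part. We also put $\cA(S^1)=B(\cH)$.
\end{definition}

\begin{lemma}\label{kin}
\begin{enumerate}
\item $W_\varphi^*\cA(I)W_\varphi=\cA(\varphi(I))$. In particular $\cA(I)$ depends only on the image of $I$ in $S^1$.
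\item $\cA(I)$ is generated by the algebras $\cA(J)$ with $\bar J\subset I$.
\item The algebras of disjoint intervals of $S^1$ commute.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from \eqref{Wcov}. Statement (2) holds for $\hat\cA$ by definition, and it passes to $\cA$ because averaging over $G$ and the parity is a normal map.

By (2), it suffices to prove (3) when $I_1$ lies to the left of $I_2$ inside one interval. A fermion in $I_1$ anticommutes with the fermions in $I_2$ and commutes with $R(\cG_{I_2})$. It therefore commutes with the even elements of $\hat\cA(I_2)$. If $\gamma\in\cG_{I_1}$, conjugation by $R(\gamma)$ acts on the generators of $\hat\cA(I_2)$ like conjugation by the constant $R(\gamma_\infty)$. So it fixes the $G$-invariant elements.
\end{proof}

We say that a symmetric operator $O\in B(\cH^2,\cH)$ is \emph{localized in $I$} if, on every finite subset of $\cS$, it is a limit of self-adjoint elements of $\cA(I)$. This property is stable under real linear combinations and under pointwise limits on $\cS$. It implies
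\begin{equation}\label{weak}
(O\Psi_1|B\Psi_2)=(\Psi_1|BO\Psi_2),\qquad B\in\cA(I)',\quad\Psi_1,\Psi_2\in\cH^2,
\end{equation}
first on $\cS$ and then by density. By (F1) and spectral truncation, $\hat T_\pm(f)$ is localized in $I$ if $f$ is real and supported in $I$.

\section{The renormalized Hamiltonian}\label{s3}

In this section we define the electric energy, compute its commutators, and prove that the total energy is self-adjoint.

\subsection{The electric energy}
Let $h\in C_0^\infty(I)$ be real, and let $\tilde h(x)=\int_{-\infty}^xh$. The electric field $E^a(h)$ is the self-adjoint operator on $\hat\cH$ defined by
\[
R(\exp(s\tilde h\tau_a))=\e^{-\i sE^a(h)}.
\]
In a chart adapted to $I$ we have $p_m^\gamma=\hat\gamma\,p_{m\gamma_\infty}$, where $\hat\gamma\in\cG$ equals $\gamma$ on $I$. Differentiating in $s$ gives
\begin{equation}\label{E}
E^a(h)=\i\Big(\int h\Big)\p_a-\rho(\alpha).
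\end{equation}
Here $\alpha=\tilde h\tau_a$ on $I$. Outside $I$, $\alpha$ is $\int h$ times a fixed smooth function which depends smoothly on $m$. In particular $E^a(h)$ is of order one, and $E^a(h')=-\rho(h\tau_a)$. The last identity is the Gauss law.

Let $Z^a(x)$ be the mean-zero primitive of the non-constant part of $J^a_+(x)+J^a_-(x)$. By (F2),
\[
Z^a(x)=\frac{\sqrt{k_a}}{2\pi}\sum_{n\neq0}|n|^{-1/2}\big(a_n\e^{\i nx}+a_n^*\e^{-\i nx}\big),
\]
where, for fixed $a$, the $a_n$ are canonical bosonic annihilation operators. (If $k_a=0$ then $Z^a=0$.) Since $a_n$ lowers $H_0$ by $|n|$, the number operator $\mathcal N_a=\sum a_n^*a_n$ commutes with $H_0$, and $\mathcal N_a\leq H_0$.

When $h$ is the delta function at $x$, the function $\alpha$ in \eqref{E} is smooth except for a jump by $\tau_a$ at $x$. On the other hand $-Z^a(x)$ is $\rho$ smeared with a sawtooth function which has the same jump. Therefore
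\begin{equation}\label{split}
E^a(x)=Z^a(x)+Y^a(x),\qquad x\in I,
\end{equation}
where $Y^a(x)=\i\p_a+\rho(\alpha_{x,m})$ is of order one and depends smoothly on $x$.

Fix an even mollifier $\delta_\ve$ supported in $[-\ve,\ve]$, and write $\delta_{\ve,x}=\delta_\ve(\cdot-x)$. We define
\[
L_\ve(x)=\sum_a\Big(E^a(\delta_{\ve,x})^2-\|Z^a(\delta_{\ve,x})\Omega\|^2\Big),\qquad L_\ve(f)=\int f(x)L_\ve(x)\,dx,\quad f\in C_0^\infty(\rr).
\]
The subtracted constant does not depend on $x$. The operator $L_\ve(x)$ is even and commutes with $R(G)$. By \eqref{Wcov}, its restriction to $\cS$ is $2\pi$-periodic in $x$.

\begin{proposition}\label{wick}
As $\ve\to0$, $L_\ve(f)$ converges in the norm of $B(\hat\cH^2,\hat\cH)$ to an operator $L(f)$. It has the following properties.
\begin{enumerate}
\item $\|L(f)\Psi\|\leq C\|f\|_{H^{-1/4}}\|\Psi\|_2$ for $f$ supported in a fixed compact set.
\item In every chart $L(f)=(\int f)\Delta+B$. For each $\kappa>0$, and for $\Psi$ supported in a fixed compact subset of the chart,
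\[
\|B\Psi\|\leq\kappa\|\Delta\Psi\|+C_\kappa\|H_0\Psi\|.
\]
If $\chi\in C^\infty(G)$, then $[L(f),\chi]$ is of order one.
\item If $f$ is real and supported in $I$, the restriction of $L(f)$ to $\cH^2$ is localized in $I$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $\supp f\subset I$ and work in a chart adapted to $I$. By \eqref{split},
\[
L_\ve=\sum_a\big({:}(Z^a_\ve)^2{:}+Z^a_\ve Y^a_\ve+Y^a_\ve Z^a_\ve+(Y^a_\ve)^2\big),
\]
where the index $\ve$ denotes convolution with $\delta_\ve$.

The first term, smeared with $f$, is a sum of normal ordered quadratic expressions in the $a_n$. Their kernels are constant multiples of $\hat f(\pm n\pm l)|nl|^{-1/2}$, times a bounded factor which tends pointwise to $1$. We have
\[
\sum_{n,l\neq0}\frac{|\hat f(\pm n\pm l)|^2}{|nl|}\leq C\sum_n|\hat f(n)|^2\,\frac{\log(2+|n|)}{1+|n|}\leq C\|f\|_{H^{-1/4}}^2 .
\]
A normal ordered quadratic expression, multiplied on the right by $(\mathcal N_a+1)^{-1}$, is bounded by a constant times the $\ell^2$ norm of its kernel. So this term obeys (1) with $\|H_0\Psi\|$ in place of $\|\Psi\|_2$. It converges in norm by dominated convergence.

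For the other terms, cut off $Y^a(x)$ outside a neighborhood of $\supp f$ and expand it as $\sum_lY_l\e^{\i lx}$. The $Y_l$ are of order one, with rapidly decreasing bounds. By (F1),
\[
\|Z^a(h)\Psi\|\leq C\|h\|_{H^{-1/2}}\|H_0^{1/2}\Psi\| .
\]
The commutator $[Y_l,Z^a(h)]$ obeys the same estimate, with a constant decreasing rapidly in $l$. Indeed it is a current smeared with the bracket of a smooth function and a primitive of $h$. Taking $h=f\e^{\i lx}$ and summing over $l$, we bound the two mixed terms by $C\|f\|_{H^{-1/2}}\|\Psi\|_2$. The last term is smooth in $x$. All three converge in norm, and this proves (1).

Only $(\int f)\Delta$ contains two derivatives along $G$. The remaining terms are bounded by $\|H_0\Psi\|$ and by
\[
\|\p_aH_0^{1/2}\Psi\|\leq\kappa\|\Delta\Psi\|+C_\kappa\|H_0\Psi\| .
\]
A change of chart produces terms of the same kind. The assertion on $[L(f),\chi]$ follows from $[E^a(h),\chi]=\i(\int h)\p_a\chi$. This proves (2).

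The spectral truncations of $E^a(h)^2$ belong to $\hat\cA(I)$. Summing over $a$ and averaging over $G$, we see that $L_\ve(x)$ is localized in $I$ when $[x-\ve,x+\ve]\subset I$. Statement (3) follows by taking limits.
\end{proof}

On $\cH^2$ the operator $L(f)$ depends only on the periodization of $f$. It is thus defined for all $f\in C^\infty(S^1)$.

\subsection{Commutation relations}
We put $b=\sum_ak_a/4\pi^2$.

\begin{proposition}\label{comm}
Let $f,h\in C^\infty(S^1)$ be real.
\begin{enumerate}
\item $[L(f),L(h)]=0$ as a form on $\cH^2$.
\item There are forms $L_\pm(x)$ on $\cS$, with matrix elements smooth in $x$, such that
\[
\i[\hat T_\pm(f),L(h)]=\int h\,(fL_\pm\mp bf')\,dx,\qquad\int h\,(L_+-L_-)\,dx=-L(h').
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Suppose that $x$ and $y$ are at distance more than $2\ve$ on $S^1$, with $\ve$ small. As in Lemma \ref{kin}, the unitary groups generated by the electric fields near $x$ rotate those near $y$ by a constant element of $G$. Hence $L_\ve(x)$ and $L_\ve(y)$ commute on $\cS$. This proves (1) when the supports are disjoint.

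In general, take a partition of unity $(\zeta_j)$ on $S^1$ by $O(1/\kappa)$ functions whose supports have length $O(\kappa)$, each support meeting only its two neighbors. Only $O(1/\kappa)$ of the commutators $[L(f\zeta_j),L(h\zeta_l)]$ can be non-zero. By the Sobolev embedding,
\[
\|f\zeta_j\|_{H^{-1/4}}\leq C\|f\zeta_j\|_{L^{4/3}}\leq C\kappa^{3/4},
\]
and likewise for $h$. By Prop.~\ref{wick} (1), each matrix element of $[L(f),L(h)]$ is $O(\kappa^{-1}\kappa^{3/2})$. We let $\kappa\to0$.

(2) The operators $\hat T_\pm(f)$ and $L_\ve(x)$ commute if $f$ vanishes near $[x-\ve,x+\ve]$. So we may assume that $f$ and $h$ are supported in one interval, and work in adapted charts. By \eqref{E} and (F2) we have $\i[\hat T_\pm(f),E^a(h)]=\pm J^a_\pm(fh)$. Hence
\begin{equation}\label{TL}
\i[\hat T_\pm(f),L_\ve(x)]=\pm\sum_a\big\{E^a(\delta_{\ve,x}),J^a_\pm(f\delta_{\ve,x})\big\}.
\end{equation}

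Insert \eqref{split}. Between vectors of $\hat\cS$, the matrix elements of $\{Y^a(y),J^a_\pm(z)\}$ and of the normal ordered part of $\{Z^a(y),J^a_\pm(z)\}$ are smooth in $(y,z)$. This is because the modes $J^a_{\pm,n}$ with $n\to+\infty$ decay rapidly on $\cF^\infty$. These terms contribute $f(x)L_\pm(x)$ to the limit of \eqref{TL}, with $L_\pm$ independent of $f$.

What remains is the scalar
\[
(\Omega|\{Z^a(y),J^a_\pm(z)\}\Omega)=\frac{k_a}{4\pi^2}\,{\rm p.v.}\cot\frac{y-z}2 .
\]
This kernel is antisymmetric. Its integral against $\delta_{\ve,x}(y)f(z)\delta_{\ve,x}(z)$ therefore equals
\[
\frac{k_a}{4\pi^2}\iint\delta_{\ve,x}(y)\delta_{\ve,x}(z)\,\frac{f(z)-f(y)}2\cot\frac{y-z}2\,dy\,dz ,
\]
which tends to $-k_af'(x)/4\pi^2$ uniformly. This proves the first identity.

If $f=1$ near $\supp h$, then \eqref{TL} and the Gauss law give $\i[\hat T_+(f)-\hat T_-(f),L_\ve(x)]=\p_xL_\ve(x)$ for $x\in\supp h$. This proves the second identity.
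\end{proof}

\subsection{Self-adjointness}

\begin{proposition}\label{sa}
Let $f_+,f_-,\nu\in C^\infty(S^1)$ be positive. Then $\hat T_+(f_+)+\hat T_-(f_-)+L(\nu)$ is self-adjoint on $\cH^2$ and bounded from below.
\end{proposition}
\begin{proof}
We write $\nu$ as the periodization of a non-negative function in $C_0^\infty(\rr)$, still denoted by $\nu$, and work on $\hat\cH$. This suffices, since the operator commutes with the projection onto $\cH$. Put
\[
K=\hat T_+(f_+)+\hat T_-(f_-),\qquad K_0=T_+(f_+)+T_-(f_-),\qquad H_r=rK+L(\nu),\quad r\geq1 .
\]

\emph{Step 1: large $r$.} In the $j$-th chart, $H_r=rK_0+(\int\nu)\Delta+B_r$. Here $B_r$ is the operator $B$ of Prop.~\ref{wick} plus a current and a function. Let $\tilde\chi_j$ be a cutoff in this chart, equal to $1$ near $\supp\chi_j$, and consider on $L^2(G;\cF)$ the operator
\[
H^{(j)}=rK_0+\Big(\int\nu\Big)\Delta+\tilde\chi_jB_r\tilde\chi_j .
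\]
By (F4) and Prop.~\ref{wick} (2), the last term has relative bound less than $1$ if $r$ equals some large $r_0$. So $H^{(j)}$ is self-adjoint on $\Dom(H_0+\Delta)$ and bounded from below.

The commutators $[H_{r_0},\chi_j]$ are of order one. Therefore, as $z\to+\infty$,
\[
(H_{r_0}+z)\sum_j\chi_j(H^{(j)}+z)^{-1}\chi_j=1+O(z^{-1/2}).
\]
Thus $H_{r_0}+z$ maps $\hat\cH^2$ onto $\hat\cH$ for all large $z$. Being symmetric, $H_{r_0}$ is self-adjoint and bounded from below.

\emph{Step 2: an a priori estimate.} We claim that, uniformly for $1\leq r\leq r_0$,
\begin{equation}\label{apriori}
\|\Psi\|_2\leq C(\|H_r\Psi\|+\|\Psi\|),\qquad\Psi\in\hat\cS .
\end{equation}
By (F4) and Prop.~\ref{wick} (2),
\begin{equation}\label{ell}
\|\Psi\|_2\leq C(\|K\Psi\|+\|L(\nu)\Psi\|+\|\Psi\|).
\end{equation}
Let $E=E^a(\delta_{\ve,x})$. The operator $K$ is bounded from below, and $[E,K]$ is of order one by (F2). Hence
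\[
{\rm Re}\,(K\Psi|E^2\Psi)=(E\Psi|KE\Psi)+{\rm Re}\,([E,K]\Psi|E\Psi)\geq-C_\ve\|\Psi\|_1^2 .
\]
We sum over $a$ and integrate against $\nu\geq0$. Since also $|(\Psi|K\Psi)|\leq C\|\Psi\|_1^2$, we obtain
\[
\|K\Psi\|^2+\|L_\ve(\nu)\Psi\|^2\leq\|(rK+L_\ve(\nu))\Psi\|^2+C_\ve\|\Psi\|_1^2 .
\]
Combined with \eqref{ell}, this gives
\[
\|\Psi\|_2\leq C\|H_r\Psi\|+C\|(L(\nu)-L_\ve(\nu))\Psi\|+C_\ve\|\Psi\|_1 ,
\]
with $C$ independent of $\ve$. By Prop.~\ref{wick} we can fix $\ve$ so that the second term is at most $\frac12\|\Psi\|_2$. The inequality $\|\Psi\|_1\leq\kappa\|\Psi\|_2+C_\kappa\|\Psi\|$ then yields \eqref{apriori}.

\emph{Step 3.} By \eqref{apriori}, $K$ is $H_r$-bounded uniformly for $1\leq r\leq r_0$. Finitely many applications of the Kato-Rellich theorem lead from $r=r_0$ to $r=1$. They preserve the domain and the boundedness from below.
\end{proof}

\section{Evolution between Cauchy surfaces}\label{s4}

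In this section we solve the Schr\"odinger equation along arbitrary paths of Cauchy surfaces, and we show that the solution is local.

\subsection{Setup}\label{ss:geom}
Let $C=\rr_t\times S^1_\theta$, with null coordinates $u=t+\theta$ and $v=t-\theta$. Every spacetime is isomorphic to a causally convex open subset $M\subset C$ with a metric $-\lambda\,du\,dv$, where $\lambda\in C^\infty(M)$ is positive; see e.g.\ \cite{BGS}. If $M=C$, we call the spacetime a \emph{cylinder} and denote it by $C_\lambda$. Near any compact subset, the metric of a spacetime agrees with that of a cylinder.

A \emph{Cauchy curve} is a positively oriented spacelike embedding $X:S^1\to M$. Write $X'=\ell_+-\ell_-$, where $\ell_+$ and $\ell_-$ are future-directed null vectors pointing to the right and to the left. Put $q=g(X',X')$. For a vector field $\xi=\xi_+\ell_++\xi_-\ell_-$ along $X$, put
\[
\nu_\xi=\vol(\xi,X')=\tfrac12q(\xi_++\xi_-).
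\]

\begin{definition}
The renormalized Hamiltonian is the operator on $\cH^2$
\[
H_X[\xi]=\hat T_+(\xi_+)+\hat T_-(\xi_-)+\frac{e^2}2L^X(\nu_\xi),\qquad L^X(h)=L(h)+b\int h\log q\,dx .
\]
\end{definition}

The term with $\log q$ makes the subtraction in $L$ refer to proper length instead of the parameter $x$. If $\xi$ is supported in $I$, then $H_X[\xi]$ is localized in $I$ and involves only the metric along $X(I)$.

A \emph{solution} along a smooth path $X_s$ is a differentiable curve $w(s)$ in $\cH$, with values in $\cH^2$, such that
\begin{equation}\label{TS}
\i\p_sw=H_{X_s}[\p_sX_s]\,w .
\end{equation}
The norm of a solution is constant, so it is determined by its initial value.

The path is \emph{timelike} if $\p_sX_s$ is future-directed timelike, that is, if its two null components are positive. In that case Prop.~\ref{sa} and Lemma \ref{kato} give a unitary propagator for \eqref{TS}, which preserves $\cH^2$.

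\subsection{Independence of the foliation}

\begin{lemma}\label{flat}
Let $X(s,t)$ be a smooth family of Cauchy curves, and let $\xi=\p_tX$, $\eta=\p_sX$. Then, as forms on $\cH^2$,
\begin{equation}\label{curv}
\p_sH[\xi]-\p_tH[\eta]+\i[H[\eta],H[\xi]]=c(s,t),\qquad c=\sum_\pm c_\pm\int(\eta_\pm'''+\eta_\pm')\xi_\pm\,dx .
\end{equation}
\end{lemma}
\begin{proof}
Both sides are bounded on $\cH^2$, so we may compute on $\cS$. In local null coordinates $X=(u,v)$ and $g=-\lambda\,du\,dv$. Then
\[
\xi_+=\p_tu/u',\qquad\xi_-=-\p_tv/v',\qquad q=-\lambda u'v',
\]
and similarly for $\eta$. It follows that $\p_s\xi_\pm-\p_t\eta_\pm=\pm(\eta_\pm\xi_\pm'-\xi_\pm\eta_\pm')$. By (F2), the terms of \eqref{curv} which contain only $\hat T_\pm$ add up to $c$. The commutator of the two electric terms vanishes by Prop.~\ref{comm} (1).

It remains to treat the terms linear in $L^X$. Differentiating $q$ gives
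\[
\p_s\log q=\eta_+'-\eta_-'+\eta_+r_++\eta_-r_-,
\]
where $r_+=\ell_+(\log\lambda)+u''/u'$ and $r_-=\ell_-(\log\lambda)-v''/v'$. Note that $r_+-r_-=(\log q)'$. Put $L^X_\pm=L_\pm+br_\pm$. For a fixed function $h$, Prop.~\ref{comm} (2) gives
\[
\p_sL^X(h)+\i[\hat T_+(\eta_+)+\hat T_-(\eta_-),L^X(h)]=\int h\,(\eta_+L^X_++\eta_-L^X_-)\,dx ,
\]
because the terms with $\eta_\pm'$ cancel. It also gives $\int h(L^X_+-L^X_-)\,dx=-L^X(h')$. The first identity holds as well with $(t,\xi)$ in place of $(s,\eta)$.

Let $\mu=\vol(\xi,\eta)=\frac12q(\xi_-\eta_+-\xi_+\eta_-)$. Then $\nu_\xi\eta_\pm-\nu_\eta\xi_\pm=\pm\mu$. So the terms linear in $L^X$ add up to
\[
\frac{e^2}2L^X\big(\p_s\nu_\xi-\p_t\nu_\eta-\mu'\big).
\]
The argument vanishes, because the pull-back of the area form by $X(s,t,x)$ is closed.
\end{proof}

\begin{lemma}\label{homotopy}
Assume in addition that the paths $[0,1]\ni t\mapsto X(s,t)$ are timelike, and let $U_s$ be their propagators from $0$ to $1$. Then for $\Psi\in\cH^2$,
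\[
\i\p_sU_s\Psi=\Big(H[\eta]|_{t=1}+\int_0^1c(s,t)\,dt\Big)U_s\Psi-U_sH[\eta]|_{t=0}\Psi .
\]
\end{lemma}
\begin{proof}
By Duhamel's formula $U_s\Psi$ is differentiable in $s$, and
\[
\i\p_sU_s\Psi=\int_0^1U_s(1,t)\,\p_sH[\xi]\,U_s(t,0)\Psi\,dt .
\]
Take $\Psi_1\in\cH^2$, and put $w_1(t)=U_s(t,1)\Psi_1$ and $w(t)=U_s(t,0)\Psi$. These curves are continuous in $\cH^2$ and $C^1$ in $\cH$. Since $H[\eta]$ is symmetric, \eqref{curv} gives
\[
(w_1|\p_sH[\xi]w)=\p_t(w_1|H[\eta]w)+c\,(w_1|w).
\]
We integrate over $t$ and use that $\Psi_1$ is arbitrary.
\end{proof}

We now consider a cylinder $C_\lambda$, and lift the Cauchy curves to the universal cover. The lifts are the pairs of functions $(u,v)$ such that $u$ and $-v$ belong to $\Diff$. They form a convex set.

\begin{proposition}\label{transport}
To any two lifted Cauchy curves $X,\tilde X$ of $C_\lambda$ one can associate a unitary $U(\tilde X,X)$ on $\cH$, unique up to a phase, with the following properties.
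\begin{enumerate}
\item It preserves $\cH^2$, and $U(X_2,X_1)U(X_1,X_0)=U(X_2,X_0)$ up to a phase.
\item Along every smooth path $X_s$ the phases can be chosen so that $U(X_s,X_0)\Psi$ solves \eqref{TS} for all $\Psi\in\cH^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $X\prec\tilde X$ if $u<\tilde u$ and $v<\tilde v$ pointwise. The straight path from $X$ to $\tilde X$ is then timelike. The piecewise smooth timelike paths from $X$ to $\tilde X$ form a convex set. Apply Lemma \ref{homotopy} to the linear homotopy between two of them, on each interval of smoothness. The boundary terms cancel at the break points and vanish at the ends. So all these paths have the same propagator up to a phase. We call it $U(\tilde X,X)$. Property (1) holds when $X_0\prec X_1\prec X_2$.

Any compact family of curves has a common lower bound $X_*$. For arbitrary $X,\tilde X$ we put
\[
U(\tilde X,X)=U(\tilde X,X_*)U(X,X_*)^* .
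\]
Passing to a common lower bound of two choices of $X_*$ shows that this is independent of $X_*$ up to a phase. Property (1) follows.

For (2), apply Lemma \ref{homotopy} to the straight paths from $X_*$ to $X_s$, and absorb $\int c\,dt$ into the phase. Uniqueness follows from (2).
\end{proof}

\subsection{Locality}

\begin{proposition}\label{local}
\begin{enumerate}
\item $U(X\circ\varphi,X)=W_\varphi$ up to a phase, for all $\varphi\in\Diff$. In particular $U(\tilde X,X)$ does not depend on the lifts, up to a phase.
\item If a path $X_s$ is constant outside a compact subset of $I$, then $U(X_1,X_0)\in\cA(I)$.
\item If $X=\tilde X$ on $I$, then $U(\tilde X,X)$ commutes with $\cA(I)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\varphi_s$ be a path in $\Diff$ which starts at the identity and is supported in $I$ modulo $2\pi$. For $X_s=X\circ\varphi_s$ the Hamiltonian is $\hat T_+(f_s)-\hat T_-(f_s)$, with $f_s=\p_s\varphi_s/\varphi_s'$. In a chart adapted to $I$ we have $W_{\varphi_s}=\Gamma(\varphi_s)$. By (F3), $W_{\varphi_s}\Psi$ solves \eqref{TS} for $\Psi\in\cS$. So (1) holds for $\varphi_1$. Such diffeomorphisms generate $\Diff$, and both sides of (1) are antimultiplicative in $\varphi$ up to phases. The last assertion holds because $W_\varphi$ is a scalar for the translation by $2\pi$.

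(2) Let $B\in\cA(I)'$, and let $w_1,w_2$ be solutions along the path. By \eqref{weak}, $(w_1|Bw_2)$ is constant. Hence $U(X_1,X_0)$ commutes with $B$.

(3) Choose lifts which agree on $I$, and let $\bar J\subset I$. The straight path from $X$ to $\tilde X$ is constant outside a compact subset of $S^1\setminus\bar J$. By (2) and Lemma \ref{kin} (3), $U(\tilde X,X)$ commutes with $\cA(J)$. We conclude by Lemma \ref{kin} (2).
\end{proof}

\section{Proof of Thm.~\ref{main1}}\label{s5}

A finite number of paths of Cauchy curves in $M$ lie in a compact set, near which $M$ agrees with a cylinder. Statement (1) of Thm.~\ref{main1} therefore follows from Props.~\ref{transport} and \ref{local} (1). In the rest of this section we construct the functor.

\subsection{Slices}
A \emph{slice} of $M$ is either a Cauchy curve, in which case we put $I=S^1$, or a positively oriented embedding $\sigma:\bar I\to M$ with spacelike acausal image, where $I$ is an interval. Let $D(\sigma)$ be the interior of the Cauchy development of $\sigma(I)$. We write $\sigma\Subset\tilde\sigma$ if $\sigma(\bar I)\subset D(\tilde\sigma)$. This relation is transitive and directed. The slices contained in any fixed smooth spacelike Cauchy surface are cofinal.

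We need an elementary geometric fact. If $\sigma\Subset\tilde\sigma$, there are a smooth path of slices $\sigma_s$ in $M$, all defined on the closure of $\tilde I$, and an element $\varphi\in\Diff$, such that
\begin{equation}\label{path}
\sigma_0\circ\varphi=\sigma\ \text{ on }I,\qquad\sigma_1=\tilde\sigma,\qquad\sigma_s=\tilde\sigma\ \text{ near }\p\tilde I .
\end{equation}

To see this, view the slices in $C$ as graphs of functions $t(\theta)$ with slope less than $1$ in absolute value. If both are Cauchy curves, interpolate between the two functions. Otherwise prolong $\sigma$ slightly. Let $t_\pm$ describe the boundaries of $J^\pm(\sigma)$, and let $\tilde t$ describe $\tilde\sigma$. The graph of $\max(t_-,\min(\tilde t,t_+))$ contains $\sigma$ and coincides with $\tilde\sigma$ near its ends. It lies in $M$ by causal convexity. Replacing the light cones by cones of slope slightly less than $1$, and smoothing the corners, we obtain a nearby spacelike curve $\sigma_0$. We then interpolate between $\sigma_0$ and $\tilde\sigma$ in the direction of $t$.

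The same construction shows that a slice extends to a Cauchy curve of $C$, which can be taken inside any neighborhood of $J^+(\sigma)$, or inside any neighborhood of $J^-(\sigma)$.

\subsection{The functor}
Let $\sigma\Subset\tilde\sigma$, and choose a path as in \eqref{path}. Its velocity has compact support in $\tilde I$, so equation \eqref{TS} makes sense and involves only the metric of $M$. By Props.~\ref{transport} and \ref{local} (2) it has a propagator $U\in\cA(\tilde I)$. We define an injective normal homomorphism
\[
\iota_{\tilde\sigma\sigma}:\cA(I)\to\cA(\tilde I),\qquad\iota_{\tilde\sigma\sigma}(B)=UW_\varphi^*BW_\varphi U^* .
\]

\begin{lemma}\label{iota}
Let $C_\lambda$ be a cylinder whose metric agrees with that of $M$ near the path. Let $X,\tilde X$ be any Cauchy curves of $C$ which extend $\sigma,\tilde\sigma$. Then
\[
\iota_{\tilde\sigma\sigma}(B)=U(\tilde X,X)\,B\,U(\tilde X,X)^*,\qquad B\in\cA(I).
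\]
Consequently $\iota_{\tilde\sigma\sigma}$ does not depend on the choices made, and $\iota_{\sigma_3\sigma_2}\circ\iota_{\sigma_2\sigma_1}=\iota_{\sigma_3\sigma_1}$ whenever $\sigma_1\Subset\sigma_2\Subset\sigma_3$.
\end{lemma}
\begin{proof}
Extend the slices of the path by $\tilde X$ outside $\tilde I$. This gives Cauchy curves $X_s$ with $X_1=\tilde X$. Up to a phase,
\[
U(\tilde X,X)=U(X_1,X_0)\,U(X_0,X_0\circ\varphi)\,U(X_0\circ\varphi,X).
\]
The first factor is $U$ and the second is $W_\varphi^*$. The third commutes with $\cA(I)$ by Prop.~\ref{local} (3), since $X_0\circ\varphi=X$ on $I$. This proves the formula. The consequences follow by choosing one cylinder for the finitely many paths involved.
\end{proof}

We define $\fA(M)$ as the $C^*$-inductive limit of the algebras $\cA(I)$ over the slices of $M$.

A morphism $M\to\tilde M$ maps slices to slices. It preserves the relation $\Subset$, the paths \eqref{path} and their Hamiltonians. It therefore induces an injective homomorphism $\fA(M)\to\fA(\tilde M)$, and this assignment is functorial.

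Suppose that the image of the morphism contains a Cauchy surface of $\tilde M$. Then a smooth spacelike Cauchy surface of $M$ is mapped to a Cauchy surface of $\tilde M$. Its slices are cofinal in both spacetimes, so the induced map is onto. This is the time-slice axiom.

Finally, two causally disjoint slices of $M$ are causally disjoint in $C$. They thus lie on a common Cauchy curve of $C$. By Prop.~\ref{local} (1) we may reparametrize them as restrictions of this curve to disjoint intervals. Lemmas \ref{iota} and \ref{kin} (3) show that their algebras commute in $\fA(M)$. This proves causality and completes the proof of Thm.~\ref{main1}. \qed

\section{Hadamard states on cylinders}\label{s6}

Throughout this section $M=C_\lambda$. The \emph{standard path} is $X_t(x)=(t,x)$. We denote its Hamiltonian by $H(t)$ and its propagator from $0$ to $t$ by $U_t$. By Lemma \ref{iota}, a faithful representation $\varpi_\lambda$ of $\fA(C_\lambda)$ is obtained by sending $B\in\cA(I)$, attached to a slice which extends to a Cauchy curve $X$, to $U(X,X_0)^*BU(X,X_0)$.

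\subsection{Smooth vectors}
Let $X$ be a Cauchy curve. We denote by $\cD_X$ the set of $\Psi\in\cH^2$ such that the solution with value $\Psi$ at $X$, along some timelike path through $X$, is smooth with values in $\cH^2$ near $X$.

\begin{proposition}\label{smooth}
If $\Psi\in\cD_X$, the solution along every timelike path through $X$ is smooth everywhere. Moreover $U(\tilde X,X)\cD_X=\cD_{\tilde X}$. The set $\cD_X$ is a dense subspace, and it depends only on the metric near $X$.
\end{proposition}
\begin{proof}
By Lemma \ref{reg}, a solution along a timelike path is smooth everywhere as soon as it is smooth near one time. Any timelike path can be prolonged so that it eventually coincides with the standard path. Consider two such prolongations, and solutions whose data are related by $U(\tilde X,X)$. By Prop.~\ref{transport} they agree on the common part up to a constant phase. This proves the first two assertions and the linearity of $\cD_X$. The dependence on the metric is clear from the definition.

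To prove density we may therefore assume that $\lambda=1$ in the far past. There $H(t)$ is a constant self-adjoint operator $H_*$, and $\cD_{X_t}=\bigcap_n\Dom H_*^n$ is dense.
\end{proof}

We put $\cD_\lambda=\cD_{X_0}$.

\subsection{Fields}\label{ss:fields}
For $f\in C_0^\infty(C)$ we define on $\cH^2$
\[
\Phi(f)=\int U_t^*\,L^{X_t}\big((\lambda f)(t,\cdot)\big)\,U_t\,dt .
\]
Let $\sff$ be a smooth, real, compactly supported symmetric $2$-tensor. We denote by $H_\sff(t)$ the derivative at $\ve=0$ of the Hamiltonian of the standard path for the metric $g+\ve\sff$. It has the form
\begin{equation}\label{Hf}
H_\sff(t)=\hat T_+(f_+)+\hat T_-(f_-)+L(f_0)+\int f_1\,dx ,
\end{equation}
where $f_\pm,f_0,f_1$ are pointwise linear functions of $\sff(t,\cdot)$ with smooth coefficients. The stress-energy tensor is
\[
\Theta(\sff)=-2\int U_t^*H_\sff(t)U_t\,dt ,
\]
extended to complex $\sff$ by linearity. Both fields are hermitian, and they are distributions with values in $B(\cH^2,\cH)$. Since
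\begin{equation}\label{trace}
\Theta(fg)=-e^2\Big(\Phi(f)+b\int f\vol\Big),
\end{equation}
it is enough to study $\Theta$.

We first check that these definitions are intrinsic.

\begin{proposition}
Replace the standard path by another timelike path which sweeps the support of the test function. Then $\Phi$ does not change, and $\Theta$ changes by a smooth tensor times the identity.
\end{proposition}
\begin{proof}
Prolong both paths so that they have the same endpoints. The linear homotopy between them consists of timelike paths of Cauchy curves for $g+\ve\sff$, if $\ve$ is small. By Lemma \ref{homotopy}, the two propagators differ by the factor $\exp(-\i\iint c\,ds\,dt)$. By Duhamel's formula, the two versions of $\Theta(\sff)$ then differ by a multiple of $\p_\ve\iint c\,ds\,dt$ at $\ve=0$.

The integrand of $c$ is a local expression in the metric, and each path of the homotopy parametrizes the same slab diffeomorphically. After integration by parts, this derivative is the integral of $\sff$ against a smooth tensor. It vanishes for $\sff=fg$, because $c$ depends only on the conformal class. The assertion on $\Phi$ follows from \eqref{trace}.
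\end{proof}

\begin{proposition}\label{hadcyl}
Statements (1)--(3) of Thm.~\ref{main2} hold on $C_\lambda$, with $\varpi=\varpi_\lambda$ and $\cD=\cD_\lambda$.
\end{proposition}
\begin{proof}
(1) Let $\Psi\in\cD_\lambda$. The curve $F(t)=H_\sff(t)U_t\Psi$ belongs to $C_0^\infty(\rr;\cH)$. The solution of $\i\dot z=H(t)z+F$ which vanishes for large $t$ is
\[
z(t)=\i\,U_t\int_t^\infty U_s^*F(s)\,ds .
\]
By Lemma \ref{reg} it is smooth with values in $\cH^2$. Before the support of $F$ it equals $-\frac\i2U_t\Theta(\sff)\Psi$. Hence $\Theta(\sff)\Psi\in\cD_\lambda$.

(2) We may take $\sff$ real and, by a partition of unity, of small support in $O$. Then for each $t$ the operator $H_\sff(t)$ is localized in an interval $J$ with $X_t(\bar J)\subset O$. Moreover $U_t^*\cA(J)U_t\subset\varpi_\lambda(\fA(O))$. Integrating \eqref{weak} over $t$ gives the weak commutation with $\varpi_\lambda(\fA(O))'$.

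Now let $\sff_1,\sff_2$ have small, causally disjoint supports. Put $O_j=U_{t_j}^*H_{\sff_j}(t_j)U_{t_j}$, and choose intervals $J_j$ as above which give causally disjoint slices. By causality and \eqref{weak}, $O_2$ commutes weakly on $\cH^2$ with $U_{t_1}^*\cA(J_1)U_{t_1}$. On finite subsets of $U_{t_1}^*\cS$, the operator $O_1$ is a limit of self-adjoint elements of this algebra. So $[O_1,O_2]=0$ as a form on $U_{t_1}^*\cS$, and by density on $\cH^2$. Integrating over $t_1,t_2$ and using (1), we obtain $[\Theta(\sff_1),\Theta(\sff_2)]=0$ on $\cD_\lambda$.

(3) Let $\zeta_0\notin\cV^+$ be a covector. There is a constant $\beta\in(-1,1)$ such that $\zeta_0(\p_t+\beta\p_\theta)<0$. We use the timelike path $(t,x)\mapsto(t,x+\beta t)$. By Prop.~\ref{local} (1) its propagator differs from the standard one only by rotations, so it defines the same field $\Theta$. In the rest of the proof $H(t)$, $U_t$ and $H_\sff(t)$ refer to this path.

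Write $\zeta=-\omega\,dt+\kappa\,dx$. In a conic neighborhood of $\zeta_0$ we have $\omega\geq C^{-1}|\zeta|$. For a fixed test tensor $\sff$ and $\Psi\in\cD_\lambda$, formula \eqref{Hf} gives
\[
\Theta(\e^{\i\omega t-\i\kappa x}\sff)\Psi=\int\e^{\i\omega t}U_t^*F_\kappa(t)\,dt,\qquad F_\kappa(t)=-2H_{\e^{-\i\kappa x}\sff}(t)U_t\Psi .
\]
The curve $F_\kappa$ is supported in a fixed compact interval. By (F1), Prop.~\ref{wick} and Prop.~\ref{smooth},
\[
\|\p_t^jF_\kappa(t)\|\leq C_j\langle\kappa\rangle^r,\qquad j\geq0,
\]
where $r$ does not depend on $j$.

By Prop.~\ref{sa}, $H(t)$ is bounded from below and has constant domain. So for large $\omega$ and all $j$,
\[
\|\p_t^j(H(t)+\omega)^{-1}\|\leq C_j\omega^{-1}
\]
on this interval. For $z\in C_0^1(\rr;\cH^2)$ we have $\p_t(\e^{\i\omega t}U_t^*z)=\e^{\i\omega t}U_t^*(\i(H+\omega)z+\p_tz)$. Taking $z=(H+\omega)^{-1}F$, we find that for every $F\in C_0^\infty(\rr;\cH)$,
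\[
\int\e^{\i\omega t}U_t^*F\,dt=\i\int\e^{\i\omega t}U_t^*\,\p_t\big((H+\omega)^{-1}F\big)\,dt .
\]
Applying this $n$ times gives $\|\Theta(\e^{\i\omega t-\i\kappa x}\sff)\Psi\|\leq C_n|\zeta|^{r-n}$ in the conic neighborhood. Hence $\zeta_0\notin\WF(\Theta(\cdot)\Psi)$.
\end{proof}

\begin{remark}
If $\lambda$ does not depend on $t$, then $\cD_\lambda=\bigcap_n\Dom H^n$. Since $\cH^2$ embeds compactly in $\cH$, the Hamiltonian has discrete spectrum. In particular a ground state exists, and all eigenstates are Hadamard.
\end{remark}

\section{Proof of Thm.~\ref{main2}}\label{s7}

It remains to pass from cylinders to an arbitrary spacetime. We first compare two cylinders which agree on a compact set.

\begin{lemma}\label{glue}
Let $K\subset C$ be non-empty, compact and causally convex, and suppose that $\lambda_1=\lambda_2$ near $K$. There is a unitary $S$ on $\cH$, with $S\cD_{\lambda_1}=\cD_{\lambda_2}$, such that:
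\begin{enumerate}
\item $S$ intertwines $\varpi_{\lambda_1}$ and $\varpi_{\lambda_2}$ on the algebras of all slices in the interior of $K$;
\item $S$ intertwines the fields of the two cylinders smeared in the interior of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sets $J^\pm(K)$ are closed and their intersection is $K$. Hence there is a smooth $\lambda_3>0$ which equals $\lambda_1$ on $J^-(K)$ and $\lambda_2$ on $J^+(K)$. We denote by $U^j$ the evolution on $C_{\lambda_j}$. For large $T$, the standard curves $X_{\pm T}$ lie in the chronological future and past $I^\pm(K)$. We put
\[
S=U^2(X_0,X_T)\,U^3(X_T,X_{-T})\,U^1(X_{-T},X_0).
\]
This unitary preserves $\cH^2$. By Prop.~\ref{smooth} it maps $\cD_{\lambda_1}$ onto $\cD_{\lambda_2}$.

(1) A slice $\sigma$ in the interior of $K$ extends to Cauchy curves $X^\pm\subset I^\pm(K)$. These can be joined to $X_{\pm T}$ by paths inside $I^\pm(K)$. Hence, up to phases,
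\[
U^1(X_{-T},X^-)=U^3(X_{-T},X^-),\qquad U^3(X_T,X^+)=U^2(X_T,X^+).
\]
It follows that, up to a phase,
\[
S\,U^1(X_0,X^-)=U^2(X_0,X^+)\,U^3(X^+,X^-).
\]
The last factor commutes with the algebra of $\sigma$ by Prop.~\ref{local} (3). This proves (1).

(2) Let $\sff$ be real, with small support in the interior of $K$. The operator $H_\sff(t)$ is the same for both cylinders. It is localized in an interval $J$ such that $X_t(\bar J)$ lies in the interior of $K$. By (1), the unitary $U^2_tS(U^1_t)^*$ commutes with $\cA(J)$. It also preserves $\cH^2$, so by \eqref{weak} it commutes with $H_\sff(t)$. We integrate over $t$.
\end{proof}

Let now $M\subset C$ be any spacetime, with conformal factor $\lambda$. We exhaust $M$ by compact, causally convex sets $K_n$, each contained in the interior of the next. We choose cylinders $C_{\lambda_n}$ with $\lambda_n=\lambda$ near $K_n$. Let $S_n$ be the unitary of Lemma \ref{glue} for $K_n$ and the pair $\lambda_n,\lambda_{n+1}$. We put $V_1=1$ and $V_{n+1}=S_nV_n$.

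For $B$ in the algebra of a slice, and for $\sff$ supported in the interior of $K_n$, with the slice also lying there, we define
\[
\varpi(B)=V_n^*\varpi_{\lambda_n}(B)V_n,\qquad\Theta(\sff)=V_n^*\Theta_{\lambda_n}(\sff)V_n,\qquad\cD=\cD_{\lambda_1}.
\]
The field $\Phi$ is defined in the same way. By Lemma \ref{glue} these operators do not depend on $n$, and $V_n\cD=\cD_{\lambda_n}$.

By Lemma \ref{iota}, $\varpi$ is compatible with the maps $\iota_{\tilde\sigma\sigma}$. It is isometric on the algebra of each slice, so it extends to a faithful representation of $\fA(M)$.

Each of the statements (1)--(3) involves only finitely many test functions. These are supported in the interior of some $K_n$, so the statement follows from Prop.~\ref{hadcyl} for $C_{\lambda_n}$. For the weak commutation in (2) we apply that proposition to small causally convex subsets of $O$ contained in $K_n$. This completes the proof of Thm.~\ref{main2}. \qed

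\appendix
\section{Background on evolution equations}\label{app}

Let $H(t)$ be self-adjoint operators on $\cH$ with common domain $\cH^2$, such that $t\mapsto H(t)\in B(\cH^2,\cH)$ is smooth. Let $t\mapsto B(t)\in B(\cH)$ and $t\mapsto F(t)\in\cH$ be smooth. We consider the equation
\begin{equation}\label{evo}
\i\dot w=(H(t)+B(t))w+F(t).
\end{equation}
The first lemma is a theorem of Kato; see \cite[Chap.~5, Thms.~2.3, 4.8 and 5.3]{P}.

\begin{lemma}\label{kato}
For every initial value in $\cH^2$, equation \eqref{evo} has a unique solution which is continuous in $\cH^2$ and $C^1$ in $\cH$. If $B=0$ and $F=0$, it is given by a unitary propagator which is bounded on $\cH^2$.
\end{lemma}

\begin{lemma}\label{reg}
If a solution of \eqref{evo} is smooth with values in $\cH^2$ near one time, then it is so at all times.
\end{lemma}
\begin{proof}
Subtracting a cut-off of $w$, we may assume that $w$ and $F$ vanish near some time $t_0$. We show by induction on $j$ that all such solutions, for all $B$ and $F$, are $C^j$ with values in $\cH^2$. The case $j=0$ is Lemma \ref{kato}.

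Work on a compact interval. Multiplying $w$ by $\e^{ct}$ adds $\i c$ to $B$, so we may assume that $Q=H+B$ is invertible. Then $\dot QQ^{-1}$ is smooth with values in $B(\cH)$. Let $z$ solve
\[
\i\dot z=(Q+\i\dot QQ^{-1})z+\i(\dot F-\dot QQ^{-1}F),\qquad z(t_0)=0 .
\]
This equation has the form \eqref{evo}, and $z$ vanishes near $t_0$. By the induction hypothesis, $z$ is $C^j$ with values in $\cH^2$.

The curve $\tilde w=Q^{-1}(z-F)$ is $C^1$ with values in $\cH^2$, and it satisfies $\i\p_t\tilde w=z=Q\tilde w+F$. By uniqueness $\tilde w=w$. Hence $\i\dot w=z$, and $w$ is $C^{j+1}$ with values in $\cH^2$.
\end{proof}

\end{document}
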